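\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\Min}{minimize}

\begin{document}

\title{Sparse Recovery without Incoherence\\ via a Randomized Matching Pursuit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Efficient decoders in compressive sensing are known to work when the sensing matrix is incoherent or has special structure, but many matrices met in applications have neither property. We show that no such condition is needed when the non-zero values of the signal are random, as they are in the usual numerical tests. For \emph{every} $M\times N$ matrix with columns in general position and \emph{every} support of size $k$, a polynomial-time algorithm recovers a vector with Gaussian non-zero entries exactly, with probability $0.99$, provided that $M\geq kN^{o(1)}$. When $N$ is proportional to $M$, it reaches $k=M/(\log M)^{O(1)}$. The coherence and the condition number do not enter these bounds, and the running time depends only on the logarithm of the condition number. More generally, for an arbitrary matrix and noisy data, the algorithm finds a vector with $kN^{o(1)}$ non-zeros whose residual is at most twice the noise level. For worst-case values this task is known to be hard. The algorithm combines a randomized greedy selection with a preconditioner that is updated as columns are selected.
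\end{abstract}

\section{Introduction}

Compressive sensing (CS) seeks to reconstruct a vector $x\in\mathbb R^N$ with at most $k$ non-zero elements from measurements $b=Ax$, where $A=[a_1,\dots,a_N]$ has $M<N$ rows. The natural decoder is
\begin{equation}\label{eq:L0}
\Min_y~\|y\|_0\quad\text{subject to}\quad Ay=b.
\end{equation}
This decoder asks very little of $A$. Call $A$ \emph{full spark} if any $M$ of its columns are linearly independent. Then \eqref{eq:L0} returns $x$ whenever $k\leq M/2$ \cite{DE}, and for almost all values of the non-zero entries whenever $k<M$ \cite{LLM}. However, \eqref{eq:L0} is NP-hard in general \cite{Nat}.

Efficient decoders ask much more. The guarantees for $L_1$ minimization need a small mutual coherence \cite{DE} or a condition such as the restricted isometry property (RIP) \cite{CRT}. Even for a random support with random signs, the theorem of \cite{CP} assumes coherence $O(1/\log N)$.

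Nonconvex metrics were proposed to deal with coherent matrices. In particular,
\[
r_\alpha(x)=\|x\|_1-\alpha\|x\|_2
\]
performs well on highly coherent over-sampled DCT matrices \cite{YLHX}, and Lou and Yan \cite{LY} made its minimization fast by computing its proximal operator. Their experiments use vectors with Gaussian non-zero entries. Their theorems give convergence to stationary points, and the recovery guarantee in \cite{YLHX} is again of RIP type. The question behind this line of work thus remains: can sparse vectors be recovered efficiently and provably from arbitrarily coherent measurements?

What is known for general matrices is mostly negative. Greedy and thresholding methods return solutions whose size is $k$ times a condition number \cite{Nat,AS}. This dependence cannot be improved to a smaller power under a small-set expansion hypothesis \cite{LMW}. Under standard complexity assumptions, \eqref{eq:L0} cannot be approximated within a factor $2^{(\log N)^{1-\epsilon}}$ \cite{AK}, even if a large residual is allowed \cite{FKT}. Positive results usually restrict the matrix \cite{KKMR}, perturb it at random \cite{AHT}, or rely on arithmetic structure in very accurate data \cite{GKZ}.

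The closest work that we know of is by Chandrasekaran, Meka, and Stavropoulos \cite{CMS}. They allow any matrix and any values, but take the support at random. They reach prediction error $\epsilon$ with about $k^4(\log\log\chi)^2\log N/\epsilon^2$ measurements, where $\chi$ is a sparse condition number. Their guarantee concerns prediction rather than recovery, and they show that preconditioners of their type must set aside $\Omega(k^2)$ columns.

In this paper, both the matrix and the support are arbitrary, and only the non-zero values are random. The price that we pay over \eqref{eq:L0} is essentially the factor
\begin{equation}\label{eq:G}
G(N,k)=C(\log N)^{9}\exp\Big(C\sqrt{\log(2N/k)\,\log\log N}\Big),
\end{equation}
where $C$ is an absolute constant. This factor is always $N^{o(1)}$, and it is polylogarithmic when $N/k$ is. Our contributions are the following.
\begin{itemize}
\item We construct a preconditioner that can be maintained while columns are projected out, in such a way that each column is substantially shortened only $O(\log^3N)$ times; see Lemma~\ref{lem:balance}.
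\item We prove in Theorem~\ref{thm:main} that, for any matrix, a randomized matching pursuit fits the data within twice the noise level using $O(kG(N,k))$ columns. This number depends neither on the conditioning nor on the accuracy.
\item We deduce exact recovery in polynomial time for every full spark matrix from $kN^{o(1)}$ measurements; see Theorem~\ref{thm:exact} and Corollary~\ref{cor:gauss}. Any decoder needs $M\geq k$. To our knowledge, no efficient decoder for all full spark matrices was known even for $k=M^{\epsilon}$ and $N=2M$.
\end{itemize}

The main obstacle is cancellation. Once the preconditioner depends on $x$, the columns in the support may nearly cancel in the new metric, and then none of them correlates with the residual. We prevent this by limiting what the preconditioner can learn about any single entry $x_i$. Columns are selected by a random rule whose Fisher information about $x_i$ is controlled by the overlap of the selected column with $a_i$. Each overlap raises a weight attached to $a_i$, and a column of large weight is in effect projected out. Hence only a few selections can reveal much about $x_i$.

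Section~\ref{sec:pre} builds the preconditioner. Section~\ref{sec:rmp} describes the algorithm and bounds the size of its output. Section~\ref{sec:exact} treats exact recovery, with two examples, and Section~\ref{sec:con} gives conclusions and open questions.

\section{Preconditioner}\label{sec:pre}

Throughout, $\|a_j\|_2\leq1$, $M\leq N$, $N\geq16$, and
\[
\ell=\lceil\log_2N\rceil,\qquad J=4\ell .
\]
We count operations in exact real arithmetic. This section does not involve $b$. It uses numbers $0<\eta\leq1$, $B\geq1$ and integers $1\leq k\leq n$ with $5Bn\leq N$, which are chosen in Section~\ref{sec:rmp}.

Let $T$ be a set of column indices, and let $P$ be the orthogonal projector onto the orthogonal complement of $\operatorname{span}\{a_j:j\in T\}$. For positive $\gamma_1,\dots,\gamma_N$, put
\[
H=\sum_j\gamma_jPa_ja_j^\top P,\qquad Q=P(I+H)^{-1},\qquad \langle v,v'\rangle_Q=v^\top Qv' .
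\]
The matrices $P$, $H$, $Q$ commute, and $0\preceq Q\preceq I$. The usual formula for ridge regression gives
\begin{equation}\label{eq:var}
\|v\|_Q^2=\min_{y\in\mathbb R^N}\Big\{\|v-Ay\|_2^2+\sum_{j\notin T}y_j^2/\gamma_j\Big\}.
\end{equation}
Thus $Q$ decreases when $T$ or any $\gamma_j$ increases. Define the \emph{length} $\rho_j$ and the \emph{score} $\tau_j$ of column $j$ by
\[
\rho_j^2=\|a_j\|_Q^2+\eta^2,\qquad \tau_j=\gamma_j\rho_j^2 .
\]
If an operation changes $\rho_j$ into $\rho_j'$, we call $d_j=1-(\rho_j'/\rho_j)^2\in[0,1)$ the \emph{loss} of column $j$ in that operation. Primes always denote values after an operation.

\begin{lemma}\label{lem:Q}
The following statements hold.
\begin{enumerate}
\item[1)] $\sum_j\gamma_j\langle a_j,v\rangle_Q^2\leq\|v\|_Q^2$ for all $v$. In particular, $\gamma_j\|a_j\|_Q^2\leq1$.
\item[2)] If $\|a_j\|_Q>0$, then adding $j$ to $T$ reduces $\|v\|_Q^2$ by $\langle a_j,v\rangle_Q^2/\|a_j\|_Q^2$. No score increases, and their total decrease is $\sum_i\tau_id_i\leq1$.
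\item[3)] If $\gamma_j$ is increased for $j$ in a set $R$, then
\[
\tau_j'\leq\tau_j\ \ (j\notin R),\qquad \sum_j\tau_j'\geq\sum_j\tau_j,\qquad \sum_j\tau_jd_j\leq\sum_{j\in R}\tau_j' .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
1) We have $QH=P-Q$, so $\sum_j\gamma_jQa_ja_j^\top Q=QHQ=Q-Q^2\preceq Q$. For the second claim, take $v=a_j$.

2) By \eqref{eq:var}, the new squared norm of $v$ is $\min_t\|v-ta_j\|_Q^2$, which gives the first claim. The second follows from 1) with $v=a_j$.

3) The first inequality holds because $Q$ decreases. So does the second, since $\sum_j\tau_j=\tr(P-Q)+\eta^2\sum_j\gamma_j$. Finally,
\[
\sum_j\tau_jd_j=\sum_j\tau_j-\sum_j\tau_j'+\sum_{j\in R}(\gamma_j'-\gamma_j)\rho_j'^2\leq\sum_{j\in R}\tau_j'.\qedhere
\]
\end{proof}

Each column also carries a \emph{weight} $\lambda_j$, which never decreases. A \emph{state} is a triple $(T,\gamma,\lambda)$, and the initial state is
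\[
T=\emptyset,\qquad \lambda_j=k/N,\qquad \gamma_j=k/(2N).
\]
We want to maintain $\tau_j\geq\lambda_j$. Raising one score lowers the others, so a small repair could shorten all columns. To make such events rare, we keep slack at $J$ levels. For $r=1,\dots,J$, let
\[
\theta_r=1+\frac rJ,\qquad D_r=\sum_j(\theta_r\lambda_j-\tau_j)_+,\qquad X_r=\frac{2^{r-1}k}{JN}.
\]
A state is \emph{balanced} if $D_r\leq X_r$ for all $r$. We use two operations.
\begin{itemize}
\item \emph{Selection} of a column $j$ with $\|a_j\|_Q>0$, in a balanced state. Add $j$ to $T$. Then multiply every $\lambda_i$ by $1+Bd_i$.
\item \emph{Pass}, in an unbalanced state. Let $r$ be the largest level with $D_r>X_r$. As long as some $j$ has $\tau_j<\theta_r\lambda_j$, take the first such $j$ and multiply $\gamma_j$ by $1+1/(4J)$. Then multiply every $\lambda_i$ by $1+d_i/(40J^2)$, where $d_i$ is the loss over the whole pass.
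\end{itemize}
To \emph{rebalance} is to make passes until the state is balanced. The next lemma holds however the selected columns are chosen.

\begin{lemma}\label{lem:balance}
Rebalance the initial state, and then make at most $n$ selections, rebalancing after each one. Then
\begin{enumerate}
\item[1)] the process ends after a number of operations polynomial in $N$ and $\log(1/\eta)$;
\item[2)] at all times $\sum_j\lambda_j\leq5Bn$ and $\tau_j\leq2\lambda_j$, and in balanced states $\tau_j\geq\lambda_j$;
\item[3)] for each column, the sum of its losses over all selections and passes is at most $2560\ell^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a balanced state, $\tau_j\geq\theta_1\lambda_j-X_1\geq\lambda_j$, because $\lambda_j\geq k/N$. We use the potential $\Psi=\sum_rD_r$, which is at most $2Jk$ initially. Adding a total weight $\mu$ raises $\Psi$ by at most $2J\mu$. By Lemma~\ref{lem:Q}, a selection lowers the scores by at most $1$ in total and adds weight $B\sum_i\lambda_id_i\leq B$. Hence it raises $\Psi$ by at most $3JB$.

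Consider a pass at a level $r<J$, and let primes denote values just before its weight update. Let $R$ be the set of $j$ for which $\gamma_j$ was raised. Immediately after $\gamma_j$ is raised,
\begin{equation}\label{eq:over}
\tau_j\leq\Big(1+\frac1{4J}\Big)\theta_r\lambda_j\leq\Big(\theta_r+\frac1{2J}\Big)\lambda_j\leq2\lambda_j,
\end{equation}
and $\tau_j$ cannot increase until $\gamma_j$ is raised again. Since $\tau_j\geq\gamma_j\eta^2$, the pass is finite. It gives $D_s'=0$ for $s\leq r$.

We claim that $D_s'\leq D_s$ for $s>r$. By \eqref{eq:over}, the set $Y=\{j:\tau_j'<\theta_s\lambda_j\}$ contains $R$. The scores outside $Y$ do not increase and the total score does not decrease, so $\sum_Y\tau_j'\geq\sum_Y\tau_j$. Therefore
\[
D_s'=\sum_{j\in Y}(\theta_s\lambda_j-\tau_j')\leq\sum_{j\in Y}(\theta_s\lambda_j-\tau_j)\leq D_s .
\]
In particular, $\Psi'\leq\Psi-X_r$, and $D_{r+1}'\leq D_{r+1}\leq2X_r$ by the choice of $r$.

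By \eqref{eq:over}, each $j\in R$ contributes at least $\lambda_j/(2J)$ to $D_{r+1}'$. Thus $\sum_R\lambda_j\leq4JX_r$, and Lemma~\ref{lem:Q} gives
\[
\sum_j\lambda_jd_j\leq\sum_j\tau_jd_j+D_{r+1}\leq2\sum_{j\in R}\lambda_j+2X_r\leq10JX_r .
\]
So the weight update adds at most $X_r/(4J)$ to the total weight, and the whole pass lowers $\Psi$ by at least $X_r/2$.

As long as no pass has had level $J$, it follows that
\begin{equation}\label{eq:amort}
\sum_{\text{passes}}X_r\leq4Jk+6JBn,\qquad
\sum_j\lambda_j\leq k+Bn+\big(k+\tfrac32Bn\big)\leq5Bn\leq N .
\end{equation}
Then $D_J\leq2N\leq N^3/(8\ell)\leq X_J$, so the next pass does not have level $J$ either. By induction, \eqref{eq:amort} always holds. The bound $\tau_j\leq2\lambda_j$ holds initially and is preserved by \eqref{eq:over}. This proves 2).

By \eqref{eq:amort} and $X_r\geq1/(JN)$, there are polynomially many passes. Each $\gamma_j$ stays between $1/(2N)$ and $2N/\eta^2$, so it is raised $O(J\log(N/\eta))$ times. This proves 1).

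Finally, a loss $d$ of column $j$ multiplies $\lambda_j$ by at least $\exp(d/(80J^2))$, while $\lambda_j$ grows by a factor of at most $N^2$ in total. The losses therefore sum to at most $160J^2\log N\leq2560\ell^3$.
\end{proof}

\begin{remark}
The numbers $\gamma_j\|a_j\|_Q^2$ are ridge leverage scores \cite{CMM}. Prescribing them is a regularized form of Forster's transform \cite{For}, and metrics of the form \eqref{eq:var} appear in sparse Bayesian learning for coherent dictionaries \cite{Wipf}. The multiplicative weights are in the spirit of \cite{Cla}, and the thresholds $\theta_r$ imitate the density thresholds used for sparse tables \cite{IKR}.
\end{remark}

\section{Randomized Matching Pursuit}\label{sec:rmp}

We allow noise in the data and make two assumptions. The first is a normalization.

\begin{assumption}\label{as:data}
$b=Ax+e$, where $\|a_j\|_2\leq1$ for all $j$, $\|e\|_2\leq\nu$ for a given $\nu\in(0,1]$, and $x$ vanishes outside a fixed set $S$ with $|S|\leq k$.
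\end{assumption}

\begin{assumption}\label{as:smooth}
There are $\phi\geq1$ and scales $s_i\in(0,1]$ with the following property. For each $i\in S$, conditionally on $e$ and on the other entries of $x$, the variable $x_i/s_i$ lies in $[-1,1]$ and has a density bounded by $\phi$.
\end{assumption}

This is the bounded-density model of smoothed analysis \cite{BV}. The scales are not known to the algorithm and may differ by any factor. For example, take any vector with entries in $[-\frac12,\frac12]$ and multiply its entries by independent factors uniform in $[0.99,1.01]$. For fixed $e$, the result satisfies Assumption~\ref{as:smooth} with $\phi=100$.

Given a failure probability $\delta\in(0,\frac12]$, put $C_1=2\cdot10^4$ and
\begin{equation}\label{eq:par}
\begin{gathered}
K=800\ell^3,\qquad \beta=\sqrt{\log(2N/k)\log K},\qquad \omega=(136J\ell)^{-2},\qquad B=\exp(\beta)/\omega,\\
\overline W=4000\,\ell\exp(\beta)\phi k/\delta,\qquad n=\lceil100C_1\ell^3\overline W\rceil,\qquad m=\lceil400\ell Bn\rceil,\qquad \eta=\nu/\sqrt n .
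\end{gathered}
\end{equation}
The integer $m$ bounds the size of the output. It is $O(\ell^9\exp(2\beta)\phi k/\delta)$, so $m\leq\phi k\,G(N,k)/\delta$ for a suitable $C$ in \eqref{eq:G}. If $m\geq N$, we simply return a least-squares solution. From now on $m<N$. In particular, Section~\ref{sec:pre} applies, and $B$, $n$, $C_1\ell^3$, $\overline W$ and $4/\delta$ are all less than $N$.

\begin{algorithm}\label{alg}
Rebalance the initial state and set $\sigma=4k$. Let $f(z)=(|z|-1)_+^J$.
\begin{enumerate}
\item Compute $z_j=\langle a_j,b\rangle_Q/(\sigma\|a_j\|_Q)$, with $z_j=0$ if $\|a_j\|_Q=0$. Draw a \emph{decision} from $\{0,1,\dots,N\}$ with probabilities proportional to $1,f(z_1),\dots,f(z_N)$.
\item If the decision is $j\geq1$, select column $j$ and rebalance. If now $|T|=n$, abort and return $0$. Otherwise go to step 1.
\item If the decision is $0$, the current \emph{round} ends. If $\sigma>4\eta$, halve $\sigma$ and go to step 1. Otherwise go to step 4.
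\item Form a set $U$ by including each $j$ independently with probability $\pi_j=\min(1,16\ell\tau_j)$. If $|T\cup U|>m$, return $0$. Otherwise return a minimizer $\hat x$ of $\|Ay-b\|_2$ over $y$ supported in $T\cup U$.
\end{enumerate}
\end{algorithm}

Note that $\sigma>2\eta$ at all times. A \emph{history} is a finite sequence of decisions that can be carried out by steps 2 and 3, in which each selected column has positive $Q$-norm. There are finitely many histories. The analysis rests on the fact that \emph{the state and $\sigma$ are functions of the history}. The data $b$ affect only the probabilities of the decisions.

For $i\in S$, define the \emph{activity} $w_i=s_i\rho_i/\sigma$. It bounds the norm $\|x_ia_i\|_Q$ in units of $\sigma$. Let $w_i(t)$ be its value when the decision that ends round $t$ is drawn, and let $W_i$ be the maximum of $w_i(t)$ over the completed rounds. We have $w_i<1$ in the first round, and $w_i\leq2w_i(t)$ throughout round $t+1$. We will see that the number of selections is controlled by $\sum_{i,t}w_i(t)$. Lemma~\ref{lem:sum} reduces this sum to the maxima $W_i$, and Lemmas~\ref{lem:stage} and~\ref{lem:tail} bound the maxima.

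\begin{lemma}\label{lem:sum}
Along every history, $\sum_tw_i(t)\leq C_1\ell^3W_i$.
\end{lemma}

\begin{proof}
If the losses of column $i$ in round $t$ sum to less than $\frac12$, then $\rho_i^2$ at most halves in that round, and $w_i(t)\geq\sqrt2\,w_i(t-1)$. By Lemma~\ref{lem:balance}, there are at most $5120\ell^3$ other rounds. So the rounds split into at most $5120\ell^3+1$ blocks of geometric growth, and each block contributes at most $W_i/(1-2^{-1/2})$.
\end{proof}

Fix $i\in S$, and condition on $e$ and on the other entries of $x$. Then $b$ is an affine function of $c=x_i/s_i$. Let $p_c(h)$ be the probability that the run begins with the history $h$. For a continuation $g$ of $h$, let $p_c(g\mid h)$ be the product of the probabilities of its decisions, so that $p_c(hg)=p_c(h)p_c(g\mid h)$.

For $u\geq0$, let $\mathcal H_u$ be the set of histories whose last decision ends the first round $t$ with $w_i(t)\geq2^u$. Let $\mathcal H_{-1}$ contain only the empty history. Along a history in $\mathcal H_u$, every decision is drawn with $w_i<2^{u+1}$. Such a history can therefore be written in a unique way as $hg$, with $h\in\mathcal H_{u-1}$ and $g$ nonempty. We call $g$ its \emph{stage} $u$. The \emph{overlap} $O(g)$ is the sum of the losses of column $i$ in the selections of $g$; losses in passes are not counted.

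For a history $h$, let $I(h)$ be the set of $c\in[-1,1]$ for which $|z_i|\leq3$ at every decision $0$ of $h$. In a fixed state, $z_i$ is affine in $c$ with slope $s_i\|a_i\|_Q/\sigma\geq w_i-\frac12$. Hence $I(h)$ is an interval, and its length satisfies
\begin{equation}\label{eq:int}
|I(h)|\leq12\cdot2^{-u}\qquad\text{for }h\in\mathcal H_u,\ u\geq-1 .
\end{equation}
So a large activity confines $c$ to a short interval. This interval depends on the history, which in turn depends on $c$. The next lemma shows that the dependence is weak in a stage with small overlap. A supremum over the empty set is taken to be $0$.

\begin{lemma}\label{lem:stage}
Let $u\geq0$, $h\in\mathcal H_{u-1}$, and $y\geq\omega$. Then
\[
\sum_{g:\ hg\in\mathcal H_u,\ O(g)\leq y}\ \sup_{c\in I(h)}p_c(g\mid h)\leq1+136J\sqrt y .
\]
\end{lemma}

\begin{proof}
Consider a modified process that starts after $h$ and stops when stage $u$ is completed or the algorithm draws no more decisions. It forbids any selection that would bring the overlap accumulated since $h$ above $y$. Among the allowed decisions, which always include $0$, it chooses with probabilities proportional to $1$ and $f(z_j)$ as before. Whether a decision is allowed does not depend on $c$.

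Let $\tilde p_c$ be the law of this process on its finitely many outcomes. Each $\tilde p_c(g)$ is a nonnegative $C^1$ function of $c\in\mathbb R$, so its derivative vanishes wherever it does. Every $g$ in the statement is an outcome, and $p_c(g\mid h)\leq\tilde p_c(g)$ because the normalizing sums can only decrease. Define the Fisher information
\[
\mathcal F(c)=\sum_{g:\ \tilde p_c(g)>0}\frac{(\partial_c\tilde p_c(g))^2}{\tilde p_c(g)} .
\]
For any $c_0\in I(h)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:ftc}
\sum_g\sup_{c\in I(h)}\tilde p_c(g)\leq\sum_g\Big(\tilde p_{c_0}(g)+\int_{I(h)}|\partial_c\tilde p_c(g)|\,dc\Big)\leq1+|I(h)|\sup_c\sqrt{\mathcal F(c)} .
\end{equation}

The derivative of $\log\tilde p_c(g)$ is a sum of one term for each decision. That term is $\partial_c\log f(z_j)$ if $j$ is drawn, or $0$ if $0$ is drawn, minus its conditional mean. These terms are martingale differences, so $\mathcal F(c)$ is the expected sum of their conditional variances. If $Z\geq1$ is the normalizing sum at one decision, the conditional variance is at most
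\begin{equation}\label{eq:step}
\frac1Z\sum_j\frac{f'(z_j)^2}{f(z_j)}(\partial_cz_j)^2,
\end{equation}
where the sum is over the allowed $j$ with $f(z_j)>0$. Let $d_i^{(j)}$ be the loss of column $i$ if $j$ is selected. By Lemma~\ref{lem:Q},
\[
(\partial_cz_j)^2=\frac{s_i^2\langle a_j,a_i\rangle_Q^2}{\sigma^2\|a_j\|_Q^2}=w_i^2d_i^{(j)} .
\]
Moreover, separating the cases $|z|\geq\frac32$ and $1<|z|<\frac32$,
\[
f'(z)^2/f(z)=J^2(|z|-1)^{J-2}\leq4J^2\big(f(z)+2^{-J}\big).
\]
Thus \eqref{eq:step} is at most $4J^2w_i^2(\bar d+N2^{-J})$, where $\bar d$ is the conditional mean of the overlap added by this decision.

The overlap never exceeds $y$, so the expected sum of the $\bar d$ is at most $y$. We have $w_i<2^{u+1}$ at every decision. There are at most $n$ selections, so by Lemma~\ref{lem:sum} the sum of $w_i^2$ over all decisions is at most $4^{u+1}(n+C_1\ell^3)\leq4^{u+1}\cdot2N$. Since $2N^22^{-J}\leq1/N\leq\omega\leq y$, we obtain
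\[
\mathcal F(c)\leq4J^24^{u+1}\big(y+2N^22^{-J}\big)\leq8J^24^{u+1}y .
\]
By \eqref{eq:int}, $|I(h)|\leq24\cdot2^{-u}$. The lemma follows from \eqref{eq:ftc} and $48\sqrt8<136$.
\end{proof}

Call a run \emph{regular} if $\max_j|z_j|\leq3$ whenever the decision $0$ is drawn.

\begin{lemma}\label{lem:tail}
If Assumptions~\ref{as:data}--\ref{as:smooth} hold, then for $i\in S$ and $0\leq u\leq\ell$,
\[
\mathbb P\big(W_i\geq2^u\text{ and the run is regular}\big)\leq250\,\phi\exp(\beta)\,2^{-u}.
\]
\end{lemma}

\begin{proof}
We keep the conditioning above. On the event in question, the run begins with some $h\in\mathcal H_u$, and $c\in I(h)$. By \eqref{eq:int}, its probability is at most
\begin{equation}\label{eq:union}
\sum_{h\in\mathcal H_u}\phi\int_{I(h)}p_c(h)\,dc\leq12\phi\,2^{-u}\sum_{h\in\mathcal H_u}\sup_{c\in I(h)}p_c(h).
\end{equation}

Call a stage $g$ \emph{heavy} if $O(g)>\omega$, and let $q(h)$ be the number of heavy stages of $h\in\mathcal H_u$. A heavy stage multiplies $\lambda_i$ by at least $1+B\omega>\exp(\beta)$. At the last decision of $h$, the state is balanced and $w_i\geq1$. Hence $\rho_i\geq\sigma>2\eta$, and Lemmas~\ref{lem:Q} and~\ref{lem:balance} give
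\[
\lambda_i\leq\tau_i\leq2\gamma_i\|a_i\|_Q^2\leq2 .
\]
Since $\lambda_i$ started at $k/N$, we get $q(h)\leq\log(2N/k)/\beta$. By the choice of $\beta$, this says that
\begin{equation}\label{eq:heavy}
K^{q(h)}\leq\exp(\beta).
\end{equation}

Now put
\[
V_u=\sum_{h\in\mathcal H_u}K^{-q(h)}\sup_{c\in I(h)}p_c(h),\qquad V_{-1}=1 .
\]
Fix $h\in\mathcal H_{u-1}$, and consider the sum of $\sup_{I(h)}p_c(g\mid h)$ over the stages $g$ that can follow it. By Lemma~\ref{lem:stage} with $y=\omega$, the stages that are not heavy contribute at most $1+1/\ell$. Every stage has $O(g)\leq2\ell$, because a selection with loss $d$ multiplies $\lambda_i$ by $1+Bd\geq2^d$, and $\lambda_i$ grows by a factor of at most $N^2$. By Lemma~\ref{lem:stage} with $y=2\ell$, the heavy stages thus contribute at most $1+544\ell\sqrt{2\ell}\leq K/\ell$. Since $I(hg)\subset I(h)$, it follows that
\[
V_u\leq(1+2/\ell)V_{u-1}.
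\]
Hence $V_u\leq(1+2/\ell)^{\ell+1}\leq\exp(3)$ for $u\leq\ell$. By \eqref{eq:heavy}, the last sum in \eqref{eq:union} is at most $\exp(\beta)V_u$. As $12\exp(3)<250$, the bound holds conditionally, and hence unconditionally.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Let $A$ be any matrix and $S$ any support, and let Assumptions~\ref{as:data}--\ref{as:smooth} hold. Algorithm~\ref{alg} uses a number of operations polynomial in $N$ and $\log(1/\nu)$, and its output satisfies
\[
\|\hat x\|_0\leq m\leq\frac{\phi k}{\delta}\,G(N,k).
\]
With probability at least $1-\delta$ over the data and the choices of the algorithm,
\[
\|A\hat x-b\|_2\leq2\nu .
\]
\end{theorem}

\begin{proof}
The bound on $\|\hat x\|_0$ holds by construction. There are $O(\log(N/\nu))$ rounds and at most $n$ selections, so the running time follows from Lemma~\ref{lem:balance}. We bound the residual in three steps.

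1) \emph{The activities are small.} If $\max_j|z_j|>3$, the decision $0$ has probability at most $2^{-J}$. Until regularity is first violated, each such state leads to a selection, so the first violation occurs at one of the first $n$ such states. The run is therefore regular except with probability $n2^{-J}\leq\delta/4$. By Lemma~\ref{lem:tail},
\[
\mathbb E\big[\min(W_i,N)\mathbf 1_{\rm regular}\big]\leq1+\sum_{u=0}^{\ell}2^{u+1}\cdot250\phi\exp(\beta)2^{-u}\leq1000\,\ell\phi\exp(\beta).
\]
We sum over $i\in S$, apply Markov's inequality, and use $\overline W<N$. With probability at least $1-\delta/2$,
\begin{equation}\label{eq:good}
\text{the run is regular and}\quad\sum_{i\in S}W_i\leq\overline W .
\end{equation}

2) \emph{On the event \eqref{eq:good}, the algorithm does not abort.} Let $E=\|b\|_Q^2/\sigma^2$. At the end of round $t$, regularity gives
\[
E=\sum_{i\in S}\frac{x_i\langle a_i,b\rangle_Q}{\sigma^2}+\frac{\langle e,b\rangle_Q}{\sigma^2}\leq3\sum_{i\in S}w_i(t)+\frac\nu\sigma\sqrt E,
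\]
and hence
\begin{equation}\label{eq:energy}
E\leq6\sum_{i\in S}w_i(t)+\nu^2/\sigma^2 .
\end{equation}
Halving $\sigma$ multiplies $E$ by $4$. A selection lowers $E$ by $z_j^2>1$, by Lemma~\ref{lem:Q}, and rebalancing does not raise it. So the number of selections in round $t+1$ is at most four times the right-hand side of \eqref{eq:energy}. There is none in the first round, where $E<1$. A round is followed by another only if $\sigma>4\eta$, so the terms $\nu^2/\sigma^2$ of these rounds sum to at most $\frac43\cdot\frac n{16}$. By Lemma~\ref{lem:sum}, the total number of selections is at most
\[
24C_1\ell^3\overline W+n/3<n .
\]
The algorithm thus reaches step 4. There $\sigma\leq4\eta$, and \eqref{eq:energy} gives
\begin{equation}\label{eq:final}
\|b\|_Q^2\leq96\eta^2\overline W+\nu^2\leq2\nu^2 .
\end{equation}

3) \emph{Sampling gives a sparse solution.} Condition on the final state. By Lemma~\ref{lem:balance}, $|U|$ has mean and variance at most $160\ell Bn$. By Chebyshev's inequality, $|T\cup U|\leq n+320\ell Bn\leq m$ except with probability $\delta/4$.

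We use the matrix Chernoff bound \cite{Tro} in the following form. If independent positive semidefinite $d\times d$ matrices have norms at most $R$ and their sum has mean $I$, then their sum is $\succeq\frac12I$ except with probability $d\exp(-1/(8R))$. The matrix
\[
Y=Q+\sum_{j\in U}\frac{\gamma_j}{\pi_j}Q^{1/2}a_ja_j^\top Q^{1/2}
\]
has mean $Q^{1/2}(I+H)Q^{1/2}=P$. Its terms with $\pi_j<1$ have norm at most $1/(16\ell)$. The other terms are deterministic and can be split into pieces of that size. Applying the bound on the range of $P$, we get $Y\succeq\frac12P$ except with probability $N\exp(-2\ell)\leq\delta/4$.

Let $v=b-A\hat x$. This vector is orthogonal to $a_j$ for all $j\in T\cup U$, so $Pv=v$. Testing $Y\succeq\frac12P$ on $(I+H)^{1/2}v$ gives $v^\top(I+H)v\leq2\|v\|_2^2$. Therefore
\[
\|v\|_2^2=\langle v,b\rangle=\big\langle(I+H)^{1/2}v,\,Q^{1/2}b\big\rangle\leq\sqrt2\,\|v\|_2\|b\|_Q,
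\]
and \eqref{eq:final} yields $\|v\|_2\leq2\nu$.
\end{proof}

\begin{remark}
For every $\epsilon<\frac12$, the factor $G(N,k)$ is eventually smaller than $2^{(\log N)^{1-\epsilon}}$. By \cite{FKT}, no polynomial-time algorithm achieves such a factor for all values of $x$, unless NP has randomized quasi-polynomial-time algorithms. So a condition like Assumption~\ref{as:smooth} is needed in Theorem~\ref{thm:main}, and a random relative perturbation of one percent is enough to remove this hardness.
\end{remark}

\begin{remark}
Noise that depends arbitrarily on $x$, such as rounding error, can be handled at a polynomial cost in accuracy. Add to $b$ an independent vector $\xi\sim\mathcal N(0,(\nu/\delta)^2I)$. Given $x$, the laws of $b+\xi$ and $Ax+\xi$ are within $\delta$ in total variation, and $\|\xi\|_2\leq\nu'=\nu\sqrt{M/\delta^3}$ except with probability $\delta$. If $\nu'\leq1$, Theorem~\ref{thm:main} with tolerance $\nu'$ then gives $\|A(\hat x-x)\|_2\leq3\nu'$ with probability at least $1-3\delta$.
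\end{remark}

\begin{remark}
Random selection in matching pursuit was proposed in \cite{EY} for the purpose of averaging representations. Randomizing choices in order to limit adaptivity is the principle of adaptive data analysis \cite{DFH}. The last sum in \eqref{eq:union} is a Shtarkov sum \cite{Sht}, and its relation to Fisher information is classical \cite{Ris}. Step 4 is standard ridge leverage score sampling \cite{CMM}.
\end{remark}

\section{Exact Recovery}\label{sec:exact}

Theorem~\ref{thm:main} does not claim that $\hat x$ is close to $x$, since $A$ may have repeated columns. Linear independence is all that has to be added.

\begin{theorem}\label{thm:exact}
Let Assumptions~\ref{as:data}--\ref{as:smooth} hold. Suppose that $2m\leq M$ and that any $2m$ columns of $A$ are linearly independent. Let $\kappa>0$ be the smallest singular value among the $M\times2m$ submatrices of $A$, and let $s=\min_{i\in S}s_i$. Then
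\begin{enumerate}
\item[1)] $\|\hat x-x\|_2\leq3\nu/\kappa$ with probability at least $1-\delta$;
\item[2)] if $e=0$ and the algorithm is run with $\nu\leq\delta\kappa s/(6\phi k)$, then $\hat x=x$ with probability at least $1-2\delta$.
\end{enumerate}
In particular, without noise and without knowledge of $\kappa$ or $s$, the vector $x$ is recovered exactly, with probability at least $1-2\delta$, in a number of operations polynomial in $N$ and $\log(1/(\kappa s))$.
\end{theorem}

\begin{proof}
1) The vector $\hat x-x$ has at most $m+k\leq2m$ non-zeros, and Theorem~\ref{thm:main} gives $\|A(\hat x-x)\|_2\leq3\nu$.

2) By Assumption~\ref{as:smooth}, the probability that $|x_i|\leq3\nu/\kappa$ for some $i\in S$ is at most $6\phi k\nu/(\kappa s)\leq\delta$. Outside this event, 1) forces $S\subset T\cup U$. The least-squares problem in step 4 then has the unique solution $x$.

For the last claim, run the algorithm with $\nu=2^{-1},2^{-2},2^{-4},\dots$, and stop as soon as $A\hat x=b$. Such an output equals $x$ by linear independence. By 2), with probability at least $1-2\delta$ we stop no later than at the first $\nu$ below $\delta\kappa s/(6\phi k)$.
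\end{proof}

We now specialize to the signal model of the experiments in \cite{LY}. We normalize the columns and assume that some upper bound on the variances is given. The quality of this bound affects only the running time, through $\log(1/s)$.

\begin{corollary}\label{cor:gauss}
There is an absolute constant $C'$ with the following property. Let $A$ be any full spark matrix and $S$ any set of at most $k$ indices. Let the entries $x_i$, $i\in S$, be independent centered Gaussians with arbitrary positive variances. If
\begin{equation}\label{eq:M}
M\geq C'k\,(\log N)^{10}\exp\Big(C'\sqrt{\log(2N/k)\log\log N}\Big),
\end{equation}
then $x$ is recovered exactly from $Ax$ with probability at least $0.99$, in the time stated in Theorem~\ref{thm:exact}. For each fixed $a\geq1$ there is a constant $C_a$ such that, for large $M$, this covers
\begin{enumerate}
\item[1)] all $|S|\leq M\exp\big(-C_a\sqrt{\log M\log\log M}\big)$, if $N\leq M^a$;
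\item[2)] all $|S|\leq M/(\log M)^{C_a}$, if $N\leq M(\log M)^a$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\delta=1/300$ and $\phi=\sqrt{2\log(2k/\delta)}$. Let $s_i$ be $\phi$ times the standard deviation of $x_i$, and rescale $b$ so that all $s_i\leq1$. The event that $|x_i|\leq s_i$ for all $i\in S$ has probability at least $1-\delta$. Conditionally on it, the $x_i/s_i$ are independent with densities at most $\phi/((1-\delta)\sqrt{2\pi})\leq\phi$. Condition \eqref{eq:M} gives $M\geq2m$, so Theorem~\ref{thm:exact} applies.

For the last two claims, let $k$ be the integer part of the stated bound. In case 1), the right-hand side of \eqref{eq:M} is $k\exp(O_a(\sqrt{\log M\log\log M}))$. In case 2), we have $\log(2N/k)\leq(a+C_a+1)\log\log M$, so it is $k(\log M)^{O(\sqrt{a+C_a})}$. Both are at most $M$ when $C_a$ is large.
\end{proof}

The first example concerns the coherent matrices used to test $L_1$-$L_2$.

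\begin{example}
The over-sampled DCT matrix of \cite{YLHX,LY} has columns $a_j=N^{-1/2}\cos(2\pi\mathbf wj/F)$, and it becomes more coherent as $F$ grows. Let $\mathbf w\in\mathbb R^M$ be drawn from any density. The functions $t\mapsto\cos(2\pi tj/F)$, $j=1,\dots,N$, are linearly independent, so each $M\times M$ minor is a non-zero analytic function of $\mathbf w$. Hence $A$ is full spark almost surely. Corollary~\ref{cor:gauss} then applies for every $F>0$, with the same number of measurements and with no separation between the indices in $S$.
\end{example}

The second example shows that minimizing $r_\alpha$ cannot give such a guarantee, even if a global minimizer is found.

\begin{example}
Let $A=[I,a]$, where $a=(t,t,\epsilon,\dots,\epsilon)^\top$ is a unit vector and $t,\epsilon>0$. This matrix is full spark, with $N=M+1$. Let $x=(x_1,x_2,0,\dots,0)$ with $x_2>0$ and $\zeta=x_1/x_2\in[1,2]$. The vector $y=x+(x_2/t)(-a,1)$ satisfies $Ay=Ax$. As $\epsilon\to0$, uniformly in $\zeta$ and in $\alpha\in[0,1]$,
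\[
\frac{r_\alpha(x)-r_\alpha(y)}{x_2}\to2-\sqrt2-\alpha\Big(\sqrt{\zeta^2+1}-\sqrt{(\zeta-1)^2+2}\Big)\geq2-\sqrt2-(\sqrt5-\sqrt3)>0 .
\]
By symmetry, for small $\epsilon$ the vector $x$ is not a minimizer of $r_\alpha$ subject to the measurements whenever $x_1/x_2\in[\frac12,2]$. For independent standard Gaussians $x_1,x_2$, this has probability more than $1/5$, however large $M$ is.
\end{example}

\section{Conclusions}\label{sec:con}

We showed that coherence does not prevent efficient sparse recovery when the non-zero values are random. A randomized matching pursuit with an adaptive preconditioner approximates $L_0$ minimization within a factor $N^{o(1)}$ for every matrix. For every full spark matrix, it recovers the signal exactly from a nearly linear number of measurements.

The results are asymptotic. The constants in \eqref{eq:par} are far too large for practical problem sizes, and we report no numerical experiments. A gap also remains between \eqref{eq:M} and the $O(k\log(2N/k))$ measurements that suffice for Gaussian matrices. We do not know whether $G(N,k)$ can be made polylogarithmic for all $k$, or constant when $N$ is proportional to $k$.

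\begin{thebibliography}{99}

\bibitem{AHT} Aigner-Horev, E., Hefetz, D., Trushkin, M.: Smoothed analysis in compressed sensing. arXiv:2505.05188 (2025)

\bibitem{AK} Amaldi, E., Kann, V.: On the approximability of minimizing nonzero variables or unsatisfied relations in linear systems. Theoret. Comput. Sci. \textbf{209}, 237--260 (1998)

\bibitem{AS} Axiotis, K., Sviridenko, M.: Sparse convex optimization via adaptively regularized hard thresholding. J. Mach. Learn. Res. \textbf{22} (2021)

\bibitem{BV} Beier, R., V\"ocking, B.: Typical properties of winners and losers in discrete optimization. SIAM J. Comput. \textbf{35}, 855--881 (2006)

\bibitem{CP} Cand\`es, E.J., Plan, Y.: Near-ideal model selection by $\ell_1$ minimization. Ann. Statist. \textbf{37}, 2145--2177 (2009)

\bibitem{CRT} Cand\`es, E.J., Romberg, J., Tao, T.: Stable signal recovery from incomplete and inaccurate measurements. Comm. Pure Appl. Math. \textbf{59}, 1207--1223 (2006)

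\bibitem{CMS} Chandrasekaran, G., Meka, R., Stavropoulos, K.: Sparse linear regression is easy on random supports. arXiv:2511.06211 (2025)

\bibitem{Cla} Clarkson, K.L.: Las Vegas algorithms for linear and integer programming when the dimension is small. J. ACM \textbf{42}, 488--499 (1995)

\bibitem{CMM} Cohen, M.B., Musco, C., Musco, C.: Input sparsity time low-rank approximation via ridge leverage score sampling. In: SODA (2017)

\bibitem{DE} Donoho, D.L., Elad, M.: Optimally sparse representation in general (nonorthogonal) dictionaries via $\ell_1$ minimization. Proc. Natl. Acad. Sci. USA \textbf{100}, 2197--2202 (2003)

\bibitem{DFH} Dwork, C., Feldman, V., Hardt, M., Pitassi, T., Reingold, O., Roth, A.: Preserving statistical validity in adaptive data analysis. In: STOC (2015)

\bibitem{EY} Elad, M., Yavneh, I.: A plurality of sparse representations is better than the sparsest one alone. IEEE Trans. Inf. Theory \textbf{55}, 4701--4714 (2009)

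\bibitem{For} Forster, J.: A linear lower bound on the unbounded error probabilistic communication complexity. J. Comput. System Sci. \textbf{65}, 612--625 (2002)

\bibitem{FKT} Foster, D., Karloff, H., Thaler, J.: Variable selection is hard. In: COLT (2015). arXiv:1412.4832

\bibitem{GKZ} Gamarnik, D., K{\i}z{\i}lda\u{g}, E.C., Zadik, I.: Inference in high-dimensional linear regression via lattice basis reduction and integer relation detection. arXiv:1910.10890 (2019)

\bibitem{IKR} Itai, A., Konheim, A.G., Rodeh, M.: A sparse table implementation of priority queues. In: ICALP (1981)

\bibitem{KKMR} Kelner, J., Koehler, F., Meka, R., Rohatgi, D.: On the power of preconditioning in sparse linear regression. In: FOCS (2021)

\bibitem{LLM} Lai, C.-K., Li, S., Mondo, D.: Spark-level sparsity and the $\ell_1$ tail minimization. arXiv:1610.06853 (2016)

\bibitem{LMW} Lin, H., Mirrokni, V., Woodruff, D.P.: The condition-number barrier in sparse least squares. arXiv:2608.02588 (2026)

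\bibitem{LY} Lou, Y., Yan, M.: Fast L1-L2 minimization via a proximal operator. J. Sci. Comput. \textbf{74}, 767--785 (2018)

\bibitem{Nat} Natarajan, B.K.: Sparse approximate solutions to linear systems. SIAM J. Comput. \textbf{24}, 227--234 (1995)

\bibitem{Ris} Rissanen, J.: Fisher information and stochastic complexity. IEEE Trans. Inf. Theory \textbf{42}, 40--47 (1996)

\bibitem{Sht} Shtarkov, Y.M.: Universal sequential coding of single messages. Probl. Inf. Transm. \textbf{23} (1987)

\bibitem{Tro} Tropp, J.A.: User-friendly tail bounds for sums of random matrices. Found. Comput. Math. \textbf{12}, 389--434 (2012)

\bibitem{Wipf} Wipf, D.: Sparse estimation with structured dictionaries. In: NIPS (2011)

\bibitem{YLHX} Yin, P., Lou, Y., He, Q., Xin, J.: Minimization of $\ell_{1-2}$ for compressed sensing. SIAM J. Sci. Comput. \textbf{37}, A536--A563 (2015)

\end{thebibliography}

\end{document}
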